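\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Localization on a single island for the one-dimensional hyperbolic Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove a pathwise form of intermittency for the wave equation on the line with multiplicative space-time white noise. Although the solution spreads through its light cone and changes sign, it is concentrated on one island whose width does not grow with time. At every time, outside an event of probability $CK^{-c}$, the part of the solution at distance more than $K$ from its highest peak carries a fraction at most $C_pe^{-K^c}$ of the $L^p$ mass, for every $p>0$. This holds for compactly supported initial data, and for constant initial data observed in a large window. The proof combines an approximate Hopf--Lax formula, obtained from Lorentz invariance, with a feedback control that amplifies the solution by a large factor at a vanishing Cameron--Martin cost.
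\end{abstract}

\tableofcontents

\section{Introduction}

We study the hyperbolic Anderson model
\begin{equation}\label{E:HAM}
\frac{\partial^2u}{\partial t^2}(t,x)=\frac{\partial^2u}{\partial x^2}(t,x)+\sqrt\theta\,u(t,x)\dot W(t,x),\qquad t>0,\ x\in\bR,
\end{equation}
where $\theta>0$ and $\dot W$ is a real space-time white noise. Let $u_0$ solve the wave equation without noise, with the given initial data. The \emph{solution} of \eqref{E:HAM} is the continuous adapted random field with locally bounded second moments that satisfies
\[
u(t,x)=u_0(t,x)+\frac{\sqrt\theta}2\int_0^t\int_{|x-y|\le t-s}u(s,y)\,W(\ud s,\ud y).
\]
The It\^o and Skorohod interpretations coincide here.

A random field is called intermittent when it concentrates on a few high and well separated peaks. For wave equations, this property has mainly been studied through the growth of moments. Our aim is to prove it for the solution itself.

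\medskip

We first review the literature. Dalang and Mueller \cite{DM} obtained matching upper and lower moment bounds in dimension three. For \eqref{E:HAM}, moment bounds and estimates on the spatial supremum at a fixed time are in \cite{CJKS}, and second moment formulas are in \cite{CD}. Bounds for noise that is fractional in time appear in \cite{BC,HW}. Exact moment asymptotics were found for time-independent noise in \cite{BCC,CH}, and the time-dependent Stratonovich equation was studied in \cite{XC,LC}. Recently, Balan, Chen and Wang \cite{BCW} determined the exact growth of all moments of order $p\ge2$ for the Skorohod equation with covariance $|t|^{-\beta}|x|^{-\alpha}$, $\alpha,\beta\in(0,1)$. Their paper is our starting point. Equation \eqref{E:HAM} is the endpoint $\alpha=\beta=1$ of their family, after normalization.

Moments are governed by rare realizations of the noise. They do not tell us how many peaks a typical realization has, or how wide these are. For the heat equation with a static potential, such questions are treated in \cite{GKM,KLMS}. For a potential that is white in time, they are localization questions for directed polymers; see \cite{CaHu,CSY,BaCh}. The strongest form, that a single region of bounded size carries almost all the mass, is known as the favorite region conjecture \cite{BaCh}. The closest results to ours are its proofs for the stationary log-gamma polymer \cite{CN} and for the stochastic heat equation \cite{DZ}. Both rely on exact solvability.

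For \eqref{E:HAM} no exact solution is known, and there is no positivity. The solution is a sum over directed paths with random signs. Physicists expect such sums to behave like positive polymers \cite{MKSW,Kardar}.

\medskip

We consider two kinds of initial data, each with a window $I$.
\begin{itemize}
\item[(a)] $u(0,\cdot)$ and $\partial_tu(0,\cdot)$ are deterministic, continuous, compactly supported and not both zero, and $I=\bR$.
\item[(b)] $u(0,\cdot)=1$ and $\partial_tu(0,\cdot)=0$, as in \cite{BCW}, and $I=[-R,R]$.
\end{itemize}
Let $X_t$ be the leftmost maximizer of $|u(t,\cdot)|$ on $I$, and let $\fm_t$ be the height reached on a set of unit length:
\[
\fm_t=\sup\big\{\lambda\ge0:\ \mathrm{Leb}\{x\in I:|u(t,x)|\ge\lambda\}\ge1\big\}.
\]
Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $c>0$ with the following property. Assume (a), or assume (b) with $t\le R\le\exp(t^c)$. Then for all $1\le K\le t$, with probability at least $1-CK^{-c}$, we have $\fm_t>0$ and
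\begin{equation}\label{E:main}
|u(t,x)|\le\fm_t\exp\big(-(|x-X_t|\wedge t)^{2c}\big)\qquad\text{for all }x\in I\text{ with }|x-X_t|>K.
\end{equation}
The constant $C$ depends only on $\theta$ and the initial data. In particular, on the same event, for every $p>0$,
\begin{equation}\label{E:mass}
\int_{I\setminus[X_t-K,X_t+K]}|u(t,x)|^p\,\ud x\le C_p\,e^{-K^c}\int_I|u(t,x)|^p\,\ud x.
\end{equation}
\end{theorem}

The estimates hold at every time, with no averaging in $t$. In case (a), they show that the probability measures proportional to $|u(t,X_t+x)|^p\,\ud x$ are tight as $t\to\infty$. In case (b), they show that one island dominates a window of length up to $\exp(t^c)$, although the law of $u(t,x)$ does not depend on $x$. Our exponent $c$ is very small and is not meant to be optimal. The proof uses the independence and Lorentz invariance of white noise, so it does not cover the colored noise of \cite{BCW}.

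\medskip

We now describe the proof. We must exclude near-ties between distant peaks. During a period of length $n$, the solution in a block of width about $n^{0.9}$ is well approximated by a solution on a ring of comparable length. Distant blocks give independent rings. Near-ties between independent quantities are rare if each can be multiplied by a large factor without noticeably changing its law.

For a positive polymer, one achieves this by adding a small constant to the potential in a tube, as in the fluctuation bounds of \cite{NP,Chatterjee}. For a signed solution, the effect of that operation has no evident sign. Instead we construct an adapted drift that makes the solution follow $e^{\varepsilon t}u$. Its Cameron--Martin norm tends to zero, while it multiplies the solution by $\exp(n^{0.01})$; see Proposition~\ref{P:amp}. The drift stabilizes the low modes of the error, in the spirit of asymptotic coupling \cite{Hairer,Mattingly}.

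A drift in the noise acts only where $u$ is not small. We therefore need to know that $u$ grows along every causal direction and is nondegenerate in every small cell. We derive this from an approximate Hopf--Lax formula with the Minkowski proper time as action, by adapting Newman's straightness argument \cite{Newman}. Its ingredients are the concentration and near-additivity methods of first-passage percolation \cite{Kesten,Alexander}. Positivity is replaced by a small-ball inequality for analytic Wiener functionals, related to those of \cite{CW,NSV}.

\medskip

Section~\ref{S:back} contains the notation and the probabilistic tools. Section~\ref{S:growth} identifies the growth of the Green function. Sections~\ref{S:ring} and~\ref{S:amp} treat the equation on a ring and construct the drift. Theorem~\ref{T:main} is proved in Section~\ref{S:proof}, and the small-ball inequality in Appendix~\ref{S:app}.

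\section{Background}\label{S:back}

This section fixes the setting and collects the estimates used in the rest of the paper.

\subsection{Notation}

By dilating space and time, we take $\theta=4$. A point $z=(t_z,x_z)$ has null coordinates $a=t+x$ and $b=t-x$. We write $y\le z$ if $|x_z-x_y|\le t_z-t_y$, which is the coordinatewise order in $(a,b)$. For $y\le z$, set
\[
\tau(y,z)=\sqrt{(t_z-t_y)^2-(x_z-x_y)^2},\qquad\Sigma_s(z)=\{w\le z:t_w=s\}.
\]
A \emph{null square} is a square in the coordinates $(a,b)$. A \emph{free wave} is a function
\begin{equation}\label{E:free}
u_0(t,x)=\tfrac12[f(x+t)+f(x-t)]+\tfrac12[g(x+t)-g(x-t)]
\end{equation}
with $f,g$ continuous. Equivalently, it is continuous and is the sum of a function of $a$ and a function of $b$.

Throughout, $n$ is a large integer and
\[
L=\lceil n^{10^{-5}}\rceil,\qquad\eta=L^{-100},\qquad m=\lceil n^{0.9}\rceil,\qquad\ell=10m.
\]
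We work on the line or on the \emph{ring} $\bR/11\ell\bZ$. Functions on the ring are viewed as periodic functions, and integrals are taken over one period. On the line, $G(z,y)=1_{\{y\le z\}}$. On the ring, $G(z,y)$ is the number of lifts of $y$ below $z$. In both cases the equation is $u(z)=u_0(z)+\int G(z,y)u(y)W(\ud y)$, and
\begin{equation}\label{E:chaos}
u(q)=u_0(q)+\sum_{k\ge1}\int u_0(y_1)G(y_2,y_1)\cdots G(q,y_k)\,W(\ud y_1)\cdots W(\ud y_k).
\end{equation}
The \emph{Green function} $\cG(p,\cdot)$ is the solution with free term $G(\cdot,p)$. On the line, Lorentz transformations preserve area and order, so the law of $\cG(p,q)$ for $p\le q$ depends only on $\tau(p,q)$. The law is the same on the ring if $t_q-t_p\le4m$. By \eqref{E:chaos}, $\cG(\cdot,q)$ is a Green function for reversed time.

Let $(\cF_s)$ be the filtration of the noise. For $t_z\ge s$, put
\[
u^s(z)=u_0(z)+\int_{t_y\le s}G(z,y)u(y)W(\ud y).
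\]
After time $s$, $u$ solves the equation with free term $u^s$. If $u_0$ is a free wave, so is $u^s$, because $1_{\{y\le z\}}=1_{\{a_y\le a_z\}}+1_{\{b_y\le b_z\}}-1$ when $t_y\le t_z$. Splitting each chain in \eqref{E:chaos} at its first point after time $s$ gives
\begin{equation}\label{E:backward}
u(q)=u^s(q)+\int_{t_y\ge s}u^s(y)\cG(y,q)W(\ud y).
\end{equation}
Given $\cF_s$, this is an It\^o integral in reversed time.

The value $u(y)$ depends only on the noise below $y$, so it is also adapted when the noise is revealed in a null direction. Thus, given $\cF_s$, \emph{$u-u^s$ is a continuous martingale along each null line}; on the ring we use this only up to time $s+4m$. Its quadratic variation from $z'$ to $z$ is the integral of $u^2$ over $\{y\le z,\ y\not\le z',\ t_y\ge s\}$.

We call $u$ a \emph{standard solution} if $u_0$ is a deterministic free wave with $|u_0|\le5$ for $t\le2n$, or if $u=\cG(0,\cdot)$ on the line. Its envelope is
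\[
U(z)=1\vee\max_{y\le z}|u(y)|,\qquad H(z)=\log U(z).
\]

Unless stated otherwise, times lie in $[0,2n]$ and positions lie in a fixed interval of length $n^2$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C\exp(-n^{c})$. Until the proof of Theorem~\ref{T:main}, $c$ and $C$ denote absolute positive constants that may change. Polynomially many such events may be intersected.

Suppose a statement holds w.o.p.\ for each value of a parameter, which ranges over a set of polynomial measure. By Fubini's theorem and Markov's inequality, w.o.p.\ it holds outside a set of parameters of measure at most $\exp(-n^c)$. We then say that it holds for \emph{most} values.

By Gronwall's lemma, the second moments of the integrands below are at most $\exp(n^{10})$. Their quadratic variations are therefore at most $\exp(n^{20})$ w.o.p. We use this without further comment.

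\subsection{Self-normalized martingale bounds}

\begin{lemma}\label{L:mart}
Let $N$ be a continuous local martingale on a compact interval, with total increment $\Delta N$ and total quadratic variation $V$. For $\lambda\ge1$ and $\delta\in(0,1]$,
\begin{equation}\label{E:self}
\bP\big(|\Delta N|>\lambda\sqrt{\delta+V},\ V\le e^{n^{20}}\big)\le C\big(n^{20}+\log(1/\delta)\big)e^{-\lambda^2/4}.
\end{equation}
If $V\le e^{n^{20}}$ w.o.p., then w.o.p.
\begin{gather}
\int1_{\{|N|\le\delta\}}\,\ud\langle N\rangle\le L\delta\sqrt{V+n^{-20}}\quad\text{for all }\delta\ge n^{-10},\label{E:occ}\\
\sqrt V\le2L\big(\sup|N|+n^{-10}\big).\label{E:osc}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{E:self}, use the exponential martingale inequality on each event $2^j\delta\le\delta+V<2^{j+1}\delta$.

Let $\varphi$ be even with $\varphi''=1_{[-\delta,\delta]}$, so that $|\varphi'|\le\delta$. By It\^o's formula, the left side of \eqref{E:occ} is at most $2\delta|\Delta N|+2|\int\varphi'(N)\ud N|$. Apply \eqref{E:self}, with $\lambda=L/8$, to $N$ and to $\delta^{-1}\int\varphi'(N)\ud N$, for all powers of two $\delta\in[n^{-10},2e^{n^{20}}]$. Rounding $\delta$ upward gives \eqref{E:occ}, which is trivial for larger $\delta$. The choice $\delta=\sup|N|+n^{-10}$ gives \eqref{E:osc}.
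\end{proof}

\begin{lemma}\label{L:unif}
Let $M(z)=\int\cK(z,y)\phi(y)W(\ud y)$ be continuous, with predictable integrand and $\sup\bE\phi^2\le\exp(n^{10})$. Suppose that $|\cK|\le n$, that $\cK(z,y)=0$ when $G(z,y)=0$, and that $\|\cK(z,\cdot)-\cK(z',\cdot)\|_{L^2}^2\le n^{10}|z-z'|$. Then w.o.p., for all $z'\le z$,
\[
|M(z)-M(z')|\le L\big\|(\cK(z,\cdot)-\cK(z',\cdot))\phi\big\|_{L^2}+n^{-10}\Big(1+\sup_{y\le z}|\phi(y)|\Big).
\]
Taking $t_{z'}=0$ gives a bound on $|M(z)|$.
\end{lemma}

\begin{proof}
Extend $M$ and $\cK$ by zero to negative times. Consider the grids $2^{-k}\bZ^2$ in null coordinates, for $k\ge k_0=\lceil50\log_2n\rceil$. Apply \eqref{E:self} with $\delta=2^{-k}$. Use $\lambda=L$ for all pairs of points of level $k_0$, and $\lambda=L+k$ for the pairs of vertices of each grid square of level $k>k_0$. All these bounds hold simultaneously w.o.p.

Let $z_k$ be the greatest point of level $k$ below $z$, and let $\phi_*=1+\sup_{y\le z}|\phi(y)|$. Then
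\[
|M(z)-M(z_{k_0})|\le C\sum_{k>k_0}(L+k)\,n^52^{-k/2}\phi_*\le n^{-15}\phi_*,
\]
and the same holds for $z'$. In the bound for the pair $(z'_{k_0},z_{k_0})$, replacing the kernels by those at $(z',z)$ costs at most $n^{-15}\phi_*$.
\end{proof}

\begin{corollary}\label{C:basic}
For a standard solution, the following hold w.o.p.\ for all $z$.
\begin{itemize}
\item[(i)] If $y\le z$ and $|u(y)|=U(z)\ge100$, then $|u|\ge U(z)/2$ on the null square of side $n^{-10}$ with top vertex $y$.
\item[(ii)] For every integer $s\le t_z$, we have $|u^s(z)|\le n^3\max_{w\in\Sigma_s(z)}U(w)$.
\end{itemize}
\end{corollary}

\begin{proof}
By Lemma~\ref{L:unif} with $\cK=G$, the oscillation of $u-u_0$ on the square is at most $n^{-3}U(z)$. In particular, the square does not reach time zero. Since $|u_0|\le5$, this gives (i). For (ii), take $\phi=u1_{\{t\le s\}}$.
\end{proof}

\subsection{Absence of cancellation}

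The next lemma is proved in Appendix~\ref{S:app}.

\begin{lemma}\label{L:small}
Let $X=\sum_kX_k\ne0$ be a Wiener chaos expansion with $\sum_ke^{40k}\|X_k\|_2^2\le A\|X\|_2^2$. Then, with constants depending only on $A$,
\[
\bP\big(\big|\log|X|-\log\|X\|_2\big|\ge s\big)\le Ce^{-c\sqrt s},\qquad s\ge0.
\]
\end{lemma}

\begin{lemma}\label{L:slab}
Let $u$ be a standard solution and fix $q$. Given the noise outside a slab $\{j\le t\le j+1\}$, the variable $X=u(q)$ is either zero or satisfies the hypothesis of Lemma~\ref{L:small} with an absolute constant $A$. Moreover, w.o.p.,
\begin{equation}\label{E:grad}
\int u(y)^2\cG(y,q)^2\,\ud y\le e^Lu(q)^2.
\end{equation}
\end{lemma}

\begin{proof}
Group the terms of \eqref{E:chaos} by their points in the slab. For $k\ge1$, the $k$-th conditional chaos $X_k$ is the integral of $u^j(y_1)h(y_k)$ over chains $y_1\le\dots\le y_k$ in the slab. Here $h$ depends only on the noise after time $j+1$. Given $y_1$ and $y_k$, the other points form a chain in a region of area at most $1/2$. Hence $\|X_k\|_2^2\le\|X_2\|_2^2/(k-2)!$ for $k\ge2$, where all norms are conditional. This gives the first assertion.

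By \eqref{E:chaos}, the Malliavin derivative is $D_yX=u(y)\cG(y,q)$. The conditional mean of its square, integrated over the slab, is $\sum k\|X_k\|_2^2\le A\|X\|_2^2$. By Markov's inequality and Lemma~\ref{L:small}, that integral is at most $e^{L/2}X^2$ w.o.p. Summing over the slabs gives \eqref{E:grad}.
\end{proof}

\section{Growth of the Green function}\label{S:growth}

Here we show that $\log|\cG(p,q)|$ is close to a positive multiple of the proper time. For $p\le q$ on the line and $\tau=\tau(p,q)$, define
\[
\mu(\tau)=\bE\log|\cG(p,q)|,\qquad\bar\mu(\tau)=\sup_{\tau'\le\tau}\mu(\tau')\ge0.
\]

\begin{lemma}\label{L:conc}
The function $\mu$ is finite, $\mu(\tau)\le\tau$, and $|\mu|\le C$ on $[0,1]$. For fixed $p\le q$, w.o.p.,
\[
\big|\log|\cG(p,q)|-\mu(\tau)\big|\le L\sqrt{1+\tau}.
\]
\end{lemma}

\begin{proof}
Take $p=0$, $q=(\tau,0)$ and $X=\cG(p,q)$. We have $\bE X=1$ and $\bE X^2=\sum_k(\tau^2/2)^k/k!^2\le e^{2\tau}$. By Lemmas~\ref{L:small} and~\ref{L:slab}, the event $\{X=0\}$ is determined by the noise outside any one slab. It is therefore trivial, and hence null.

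Let $F=\log|X|$. By the same lemmas, resampling one slab changes $F$ by at most $Cr^2$ in $L^r(\Omega)$, for $r\ge2$. So $F$ minus an independent copy is integrable, and hence $F$ is integrable. Burkholder's inequality for the martingale that reveals the slabs gives $\|F-\bE F\|_r\le Cr^3\sqrt{1+\tau}$. This implies the concentration estimate. The bounds on $\mu$ follow from Jensen's inequality and, for $\tau\le1$, from Lemma~\ref{L:small}.
\end{proof}

Let $\cN$ be the set of points with null coordinates in $n^{-20}\bZ$.

\begin{lemma}\label{L:junction}
Let $u$ be a standard solution.
\begin{itemize}
\item[(i)] W.o.p., for all $z$ and all integers $s\le t_z$, with $t_z-s\le4m$ on the ring,
\[
H(z)\le\max_{w\in\Sigma_s(z)}\big[H(w)+\bar\mu(\tau(w,z))\big]+3L\sqrt{1+t_z-s}.
\]
On the line, if $u_0$ vanishes outside $\{z\ge p\}$, then also $H(z)\le\bar\mu(\tau(p,z))+3L\sqrt{1+t_z}$ for all $z\ge p$.
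\item[(ii)] Fix $q$. W.o.p., for most $y\le q$, with $t_q-t_y\le4m$ on the ring,
\[
\log|u(q)|\ge\log|u(y)|+\mu(\tau(y,q))-2L\sqrt{1+\tau(y,q)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $q\in\cN$. Lemma~\ref{L:conc} bounds $\cG(y,q)$ for most $y$. By Corollary~\ref{C:basic}(i) in reversed time, if $|\cG(y,q)|\ge100$, then $|\cG(\cdot,q)|\ge|\cG(y,q)|/2$ on a null square of side $n^{-10}$ between $y$ and $q$. Hence, w.o.p.,
\[
\log|\cG(y,q)|\le\bar\mu(\tau(y,q))+2L\sqrt{1+\tau(y,q)}\quad\text{for all }y\le q\text{ with }t_y\ge s.
\]
By \eqref{E:backward} and \eqref{E:self}, w.o.p.,
\[
|u(q)|\le n^2\Big(1+\sup_{y\le q,\ t_y\ge s}|u^s(y)\cG(y,q)|\Big).
\]
By Corollary~\ref{C:basic}(i), either $U(z)\le100$, or $U(z)\le2|u(q)|$ for some $q\in\cN$ below $z$. If $t_q\le s$, then $|u(q)|\le\max_{\Sigma_s(z)}U$. Otherwise, use the two displays and Corollary~\ref{C:basic}(ii), noting that $\tau(y,q)\le\tau(w,z)$ for $w\in\Sigma_s(y)$. Powers of $n$ are absorbed in $e^L$. For the second assertion, take $s=0$; only points $y\ge p$ contribute.

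(ii) By \eqref{E:grad}, $|u(y)\cG(y,q)|\le e^L|u(q)|$ outside a set of measure $e^{-L}$. Now apply Lemma~\ref{L:conc} for most $y$.
\end{proof}

\begin{proposition}\label{P:gamma}
There is $\gamma>0$ such that $|\mu(\tau)-\gamma\tau|\le C(1+\tau)^{2/3}$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
Let $u=\cG(0,\cdot)$.

\textbf{Step 1. Existence of $\gamma\ge0$.} Let $\tau\le n$, $q=(\tau,0)$ and $\Delta=n^{2/3}$. If $\tau\ge1$, consider the points with $\tau-n^{-2}\le a_y\le\tau$ and $0\le b_y\le n^{-2}$. They satisfy $\tau(0,y)\le1$ and $\tau(y,q)\le1$. Lemmas~\ref{L:conc} and~\ref{L:junction}(ii) therefore give $\mu(\tau)\ge-\Delta$. This also holds for $\tau\le1$.

Let $\tau'\le\tau$ and $w=(\tau',0)$. We claim that
\begin{equation}\label{E:super}
\mu(\tau)\ge\mu(\tau')+\mu(\tau'')-\Delta\quad\text{for some }\tau''\in[\tau-\tau',\tau].
\end{equation}
Take a realization in which the preceding estimates hold. If $U(w)<100$, then $\mu(\tau')\le\Delta$ and we take $\tau''=\tau$. Otherwise, apply Lemma~\ref{L:junction}(ii) at a point of the square that Corollary~\ref{C:basic}(i) provides below $w$.

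From \eqref{E:super}, we get first $\mu(\tau)\ge\bar\mu(\tau)-2\Delta$, and then $\mu(\tau)\ge\mu(\tau')+\mu(\tau-\tau')-3\Delta$. For integers $j,k$ with $j+k\le n$, the two bounds in Lemma~\ref{L:junction}(i) give $\mu(j+k)\le\bar\mu(j)+\bar\mu(k)+\Delta$. Thus
\[
|\mu(j+k)-\mu(j)-\mu(k)|\le C(j+k)^{2/3}.
\]
By the subadditive lemma with errors \cite{Hammersley}, $\mu(k)/k$ converges to some $\gamma$, and $\gamma\in[0,1]$. Summing the errors along $k,2k,4k,\dots$ gives the stated rate for integers. Since $\mu\ge\bar\mu-2\Delta$, it extends to real $\tau$.

\textbf{Step 2. Positivity.} Suppose that $\gamma=0$. Put $S(z)=\int_{y\le z}u(y)^2\ud y$ and $k=n^{1/4}$. All statements in this step hold w.o.p. By Lemma~\ref{L:junction}(i), $S\le\exp(n^{0.7})$. Lemma~\ref{L:unif} gives $|u-1|\le L\sqrt S+2n^{-10}U$ in the cone. It follows that $U\le2+2L\sqrt S$. Also $S\ge L^{-3}$ at $(t,x)=(1,0)$, since otherwise $u\ge1/2$ between the origin and that point.

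Let $z^*$ maximize $e^{-t/k}S$ over $t\le n$. Write $t^*,a^*,b^*$ for its coordinates and $S^*=S(z^*)$. Then $S^*\ge L^{-4}e^{t^*/k}$, so $t^*\le k\log(L^4S^*)\le2n^{0.95}$. For $t\le t^*+2k$, we therefore have
\[
S\le S^*e^{(t-t^*)/k},\qquad u^2\le8+8L^2S^*e^{(t-t^*)/k}.
\]
In this region, the integral of $u^2$ along any null line is at most $kL^5S^*$. Writing $u$ in null coordinates, Lemma~\ref{L:unif} yields
\begin{equation}\label{E:mod0}
|u(a,b)-u(a',b)|\le2L^{-3/2}\sqrt{S^*}\qquad\text{if }|a-a'|\le(kL^{10})^{-1}.
\end{equation}

We use Lemma~\ref{L:mart} on all segments $[0,j]$, $j$ an integer, of most null lines. For $b\in[b^*,b^*+k]$, the martingale $u(\cdot,b)$ on $[0,\lceil a^*\rceil]$ has quadratic variation at least $S^*$. By \eqref{E:osc}, it reaches $\sqrt{S^*}/(3L)$ in absolute value for most such $b$. Then \eqref{E:mod0} gives
\[
\int_0^{a^*+2}u(a,b)^2\,\ud a\ge\frac{S^*}{kL^{13}}.
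\]
Now let $a\in[a^*+2,a^*+k]$. The martingale $u(a,\cdot)$ on $[0,\lceil b^*+k\rceil]$ has quadratic variation at most $e^2S^*$. The density of that variation is at least $S^*/(2kL^{13})$ for most $b\in[b^*,b^*+k]$. Apply \eqref{E:occ} with $\delta=L^{-15}\sqrt{S^*}$. For most $a$, the set of these $b$ with $|u(a,b)|\le\delta$ has measure at most $Ck/L$. Integrating $u^2$ over $[a^*,a^*+k]\times[b^*,b^*+k]$, we get $eS^*\ge k^2\delta^2/8$. This is false for large $n$.
\end{proof}

Put $\Delta_k=C_0Lk^{2/3}$, with $C_0$ a large constant. By Lemma~\ref{L:junction}(i), w.o.p., whenever $s$ is an integer and $1\le k=t_z-s\le4m$,
\begin{equation}\label{E:HLup}
H(z)\le\max_{w\in\Sigma_s(z)}\big[H(w)+\gamma\tau(w,z)\big]+\Delta_k.
\end{equation}
Iterating with steps of order $m$, we obtain, on the line and on the ring,
\begin{equation}\label{E:global}
H(z)\le\gamma t_z+n^{3/4}\quad\text{for all }z.
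\end{equation}

Fix a small absolute constant $\kappa>0$. It is taken smaller than $10^{-6}$ and smaller than half of each of the finitely many exponents implicit in ``w.o.p.'' and ``most''. These exponents do not depend on $\kappa$. We call $u_0$ \emph{nondegenerate at $x_0$} if
\[
\int_0^1\int_{x_0-1}^{x_0+1}u_0(t,x)^2\,\ud x\,\ud t\ge\exp(-n^\kappa).
\]

\begin{lemma}\label{L:start}
Let $u$ be a standard solution with $u_0$ nondegenerate at $x_0$, and let $p_0=(2,x_0)$. For fixed $q\ge p_0$ with $t_q\le m$, w.o.p.,
\[
\log|u(q)|\ge\gamma\tau(p_0,q)-CLt_q^{2/3}.
\]
\end{lemma}

\begin{proof}
We have $|u_0|\ge e^{-L}$ on a subset of $[0,1]\times[x_0-1,x_0+1]$ of measure at least $\exp(-2n^\kappa)$. Since $\|u(y)\|_2\ge|u_0(y)|$, Lemmas~\ref{L:small} and~\ref{L:slab} give $|u(y)|\ge e^{-2L}$ for most $y$ in this set. These points lie below $p_0$. Apply Lemma~\ref{L:junction}(ii) at one of them.
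\end{proof}

\section{The equation on a ring}\label{S:ring}

In this section and the next, $u$ is a standard solution on the ring and $u_0$ is nondegenerate at some $x_0$. We show that at late times $u$ is regular relative to its envelope.

\subsection{Growth in every causal direction}

We begin with the lower bound that matches \eqref{E:HLup}.

\begin{lemma}\label{L:coarse}
W.o.p., $H(n,x_0)\ge\gamma n-n^{3/4}$ and
\begin{equation}\label{E:coarse}
|H(z)-\gamma t_z|\le Cn^{0.8}\quad\text{for }t_z\ge n/4.
\end{equation}
Moreover, for all $w\le z$ at integer times with $t_w\ge n/4$ and $L^4\le k=t_z-t_w\le2m$,
\begin{equation}\label{E:HLlow}
H(z)\ge H(w)+\gamma\tau(w,z)-\Delta_k.
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{E:HLlow} with the condition $t_w\ge n/4$ replaced by
\begin{equation}\label{E:cond}
t_w\ge m,\qquad H(w)\ge\gamma t_w-n^{0.85}.
\end{equation}
By \eqref{E:global}, the maximum defining $U(w)$ is then attained after time $t_w-m$. Let $q$ be the greatest point of $\cN$ below $z$. Take the square that Corollary~\ref{C:basic}(i) provides below $w$. Points $y$ in its lowest quarter satisfy $y\le q$ and $\tau(y,q)\ge\tau(w,z)$. By Lemma~\ref{L:junction}(ii),
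\[
H(z)\ge H(w)+\gamma\tau'-CL(1+\tau')^{2/3}\quad\text{for some }\tau'\ge\tau(w,z).
\]
The right side increases in $\tau'$ for $\tau'\ge L^4$, so we may assume $\tau'\le k$. This gives \eqref{E:HLlow}.

By Lemma~\ref{L:start}, $H(m,x_0)\ge\gamma m-CLm^{2/3}$. Let $t_z\ge n/5$ be an integer, and choose the lift of $z$ with $|x_z-x_0|\le11\ell$. Follow the segment from $(m,x_0)$ to $z$ in integer time steps between $m/2$ and $m$. The errors $\Delta_k$ add up to $O(Ln^{0.7})$, and the loss of proper time is $O(\ell^2/n)=O(n^{0.8})$. So \eqref{E:cond} is preserved at each step. Together with \eqref{E:global} and the monotonicity of $H$, this proves \eqref{E:coarse}, and hence \eqref{E:HLlow}. On the vertical segment there is no loss of proper time.
\end{proof}

\begin{proposition}\label{P:causal}
W.o.p., for all $y\le z$ with $t_z\ge0.4n$,
\begin{equation}\label{E:causal}
U(y)\le CU(z)\exp\big(-(t_z-t_y)/L^4\big).
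\end{equation}
\end{proposition}

\begin{proof}
Fix $z$ at an integer time $t_z\ge n/3$. Consider the lags $k=2^jL^4\le m$. Call $w\in\Sigma_{t_z-k}(z)$ \emph{good} if
\[
H(z)\le H(w)+\gamma\tau(w,z)+2\Delta_k,
\]
and set $v(w)=(x_z-x_w)/k$. Good points exist by \eqref{E:HLup}.

Let $w$ be good at lag $k\le m/2$. Apply \eqref{E:HLup} at $w$, with lag $k$, and let $w'$ be a maximizer. Then
\[
H(z)\le H(w')+\gamma\tau(w',w)+\gamma\tau(w,z)+3\Delta_k.
\]
Since the second derivative of $\sqrt{1-v^2}$ is at most $-1$,
\[
\tau(w',z)-\tau(w',w)-\tau(w,z)\ge k\,(v(w)-v(w'))^2.
\]
As $3\Delta_k\le2\Delta_{2k}$, the point $w'$ is good at lag $2k$. Comparing with \eqref{E:HLlow} for the pair $(w',z)$, we find $|v(w)-v(w')|\le CL^{1/2}k^{-1/6}$.

At the largest lag, \eqref{E:coarse} shows that every good point has $|v|\le Cn^{-0.05}$. Summing over the lags, a good point $w$ at lag $k=L^4$ has $|v(w)|\le CL^{-1/6}\le1/2$.

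Let $z'\ge z$ with $t_{z'}=t_z+k$. The segment from $w$ to $z'$ has speed at most $3/4$, so $\tau(w,z')\ge1.3k$. On the other hand, $\tau(w,z)\le k$. By \eqref{E:HLlow},
\[
H(z')\ge H(z)+0.3\gamma k-4\Delta_k\ge H(z)+6.
\]

Finally, let $y\le z$ with $t_z\ge0.4n$. At least one sixth of the segment from $y$ to $z$ lies after time $n/3$. Apply the last inequality repeatedly along that part, and use the monotonicity of $H$ on the rest.
\end{proof}

\subsection{Nondegeneracy in small cells}

A \emph{cell} is a set $Q=[j\eta,(j+1)\eta)\times[i\eta,(i+1)\eta)$. Let $t_Q=j\eta$, $U_Q=U(j\eta,i\eta)$ and $Q^+=Q+(3\eta,0)$. Every point of $Q^+$ lies above every point of $Q$.

Divide $Q^+$ into squares of side $\eta^2$. Let $E_Q$ be the first of these, in a fixed order, on which $\sup|u^{t_Q}|$ is largest. Note that $E_Q$ is $\cF_{t_Q}$-measurable.

\begin{lemma}\label{L:cells}
W.o.p., the following hold for every cell with $0.45n\le t_Q\le n$. Within distance $10\eta$ of $Q$, we have $U_Q/2\le U\le2U_Q$. On $E_Q$, both $|u|$ and $|u^{t_Q}|$ are at least $\eta U_Q$.
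\end{lemma}

\begin{proof}
By \eqref{E:coarse}, $U$ is exponentially large at these times, so $u_0$ is negligible. Lemma~\ref{L:unif} and \eqref{E:causal} give, for $z'\le z$ with $|z-z'|\le1$ and $t_z\ge0.4n$,
\begin{equation}\label{E:modulus}
|u(z)-u(z')|\le\big(CL^3|z-z'|^{1/2}+n^{-9}\big)U(z).
\end{equation}
By \eqref{E:causal}, the maximum defining $U(z)$ is attained at a point $y$ with $t_z-t_y\le CL^4$. If $|z-z'|\le L^{-7}$, apply \eqref{E:modulus} to $y$ and to the greatest point below both $y$ and $z'$. This gives $U(z')\ge U(z)/2$, and hence the first assertion.

Choose a null square $\mathcal I'\times\mathcal J'\subset Q^+$ of side $\eta/4$, with vertices in $(\eta/4)\bZ^2$. Let $y$ maximize $|u|$ below its bottom vertex. By \eqref{E:modulus}, $|u|\ge U_Q/4$ on a null square $\mathcal I\times\mathcal J$ below $y$, of side $L^{-7}$ and with vertices in the same grid. We now carry this lower bound to $Q^+$, first along one null direction and then along the other.

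Let $s=\lfloor t_Q\rfloor-m$. By Corollary~\ref{C:basic}(ii) and \eqref{E:coarse}, $|u^s|\le n^{-10}U_Q$. We use \eqref{E:osc} for $u-u^s$ on all grid segments of most null lines.

For $b\in\mathcal J'$, the quadratic variation in $a$ over $\mathcal I$ is at least $cL^{-14}U_Q^2$. Hence $\sup_{a\in\mathcal I}|u(a,b)|\ge2L^{-9}U_Q$ for most $b\in\mathcal J'$. By \eqref{E:modulus}, half of this height is kept on an interval of length $L^{-25}$, so
\[
\int_{\mathcal I}u(a,b)^2\,\ud a\ge L^{-43}U_Q^2.
\]
For $a\in\mathcal I'$, the quadratic variation in $b$ over $\mathcal J'$ is therefore at least $c\eta L^{-43}U_Q^2$. A second use of \eqref{E:osc} gives $\sup_{Q^+}|u|\ge L^{-73}U_Q$.

By Lemma~\ref{L:unif}, $|u-u^{t_Q}|\le CL\eta U_Q$ on $Q^+$. By \eqref{E:modulus}, the oscillation of $u$ on $E_Q$ is at most $CL^3\eta U_Q$. Both errors are $O(L^{-97}U_Q)$, and the second assertion follows from the choice of $E_Q$.
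\end{proof}

\section{Amplification by a change of measure}\label{S:amp}

We now show that the height of the solution on the ring can be multiplied by a large factor at almost no cost in probability.

\begin{proposition}\label{P:amp}
Let $B$ be a compact interval and $Y=\max_{x\in B}U(n,x)$. For every $\lambda>0$,
\[
\bP(Y\ge\lambda)\le(1+n^{-0.01})\,\bP\big(Y\ge\lambda e^{n^{0.01}}\big)+Ce^{-n^c}.
\]
\end{proposition}

\begin{proof}
We work up to time $n$. Set $\varepsilon=4n^{-0.99}$ and $\psi(z)=\exp(\varepsilon(t_z-n/2)_+)$.

\textbf{Step 1. The controlled solution.} Define
\[
\xi(z)=u_0(z)(1-\psi(z))+\int G(z,y)\big(\psi(y)-\psi(z)\big)u(y)W(\ud y),
\]
and, for $y$ in the cell $Q$,
\[
\cK(z,y)=G(z,y)-\eta^{-4}\int_{E_Q}G(z,y')\,\ud y'.
\]
This kernel is predictable, since $E_Q$ is chosen at time $t_Q$. As $E_Q$ lies above $Q$, we have $0\le\cK\le G$. The kernel satisfies the hypotheses of Lemma~\ref{L:unif}. By Picard iteration and Kolmogorov's criterion, the linear equation
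\[
r(z)=\xi(z)+\int\cK(z,y)r(y)W(\ud y)
\]
has a continuous adapted solution, which vanishes up to time $n/2$. Set
\[
u'=\psi u+r,\qquad\zeta=\sum_Q\eta^{-4}1_{E_Q}\int_Qr(y)W(\ud y).
\]
Then $\zeta$ is predictable, and substitution gives
\begin{equation}\label{E:controlled}
u'(z)=u_0(z)+\int G(z,y)u'(y)W(\ud y)-\int G(z,y)\zeta(y)\,\ud y.
\end{equation}
Thus the source that the error $r$ creates in $Q$ is removed shortly afterwards, on the set $E_Q$ where $u$ is large.

\textbf{Step 2. The error is small.} All bounds in this step hold w.o.p. Let $t_z\ge n/2$. At lag $s=t_z-t_y$, the kernel $G(z,y)(\psi(y)/\psi(z)-1)$ is bounded by $\varepsilon s(1+s)$ and is supported on a set of length at most $2s$. By \eqref{E:causal}, its product with $u$ has $L^2$ norm at most $C\varepsilon L^{12}U(z)$. Lemma~\ref{L:unif} and \eqref{E:coarse} then give $|\xi|\le\varepsilon L^{14}\psi U$.

At lag $s$, $\cK(z,y)$ vanishes unless $x_y$ is within $C\eta$ of $x_z\pm s$, modulo the period, and there $\cK\le2$. Let $\cR=\sup|r|/(\psi U)$, which is finite by continuity. By \eqref{E:causal},
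\[
\|\cK(z,\cdot)r\|_{L^2}\le CL^2\sqrt\eta\,\cR\,\psi(z)U(z).
\]
Lemma~\ref{L:unif} now yields $\cR\le\varepsilon L^{14}+CL^3\sqrt\eta\,\cR+n^{-10}(1+\cR)$. Therefore
\begin{equation}\label{E:R}
\cR\le\varepsilon L^{15}.
\end{equation}

\textbf{Step 3. The cost is small.} By \eqref{E:self}, \eqref{E:R} and Lemma~\ref{L:cells}, w.o.p., on every $E_Q$ where $\zeta\ne0$,
\[
|\zeta|\le C\varepsilon L^{16}\eta^{-3}\psi U_Q,\qquad|u'|\ge\tfrac12\eta\psi U_Q.
\]
Define $v=-\zeta/u'$ where $u'\ne0$ and $|\zeta/u'|\le\varepsilon\eta^{-5}$, and $v=0$ elsewhere. Then $v$ is predictable, $u'v=-\zeta$ everywhere w.o.p., and always
\[
\int v^2\,\ud y\le11\ell n\,\varepsilon^2\eta^{-10}\le n^{-0.06}.
\]
Let $\ud\widetilde\bP/\ud\bP=\exp(-\int v\,\ud W-\frac12\int v^2)$. By Girsanov's theorem, $\dot W+v$ is a white noise under $\widetilde\bP$. Let $\widetilde u$ be the solution that it drives, and let $\widetilde Y$ be the corresponding height. The law of $\widetilde Y$ under $\widetilde\bP$ is that of $Y$ under $\bP$.

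By \eqref{E:controlled}, $\widetilde u$ and $u'$ solve the same linear equation up to the stopping time at which $\int|\zeta+u'v|$ becomes positive. Hence $\widetilde u=u'$ w.o.p.\ under $\bP$.

The maximum defining $Y$ is attained at a point $y$ with $|u(y)|=U(y)$ and $t_y\ge n-CL^4$. So, w.o.p.,
\[
\widetilde Y\ge\psi(y)(1-\cR)Y\ge e^{n^{0.01}}Y.
\]
Finally, the exponential martingale inequality gives $\ud\bP/\ud\widetilde\bP\le1+n^{-0.01}$ w.o.p.\ under $\bP$. The last two estimates prove the proposition.
\end{proof}

\section{Localization}\label{S:proof}

We first localize the solution at a single scale, and then iterate.

\subsection{Decomposition of a free wave}

For a free wave $u^s$ starting at time $s$ and $j\in\bZ$, let
\[
\nu_j(u^s)=\sup\{|u^s(t,x)|:s\le t\le s+1,\ |x-j|\le1\}.
\]
Write $u^s$ in the form \eqref{E:free}, with time measured from $s$. Its $j$-th \emph{piece} is the free wave built from
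\[
f_j(x)=(1-|x-j|)_+f(x),\qquad g_j(x)=g\big((x\vee j)\wedge(j+1)\big).
\]
The pieces add up to $u^s$, and the $j$-th piece vanishes outside $\{z\ge(s-1,j)\}$. By \eqref{E:free}, the oscillation of $g$ on $[j,j+1]$ is at most $4\nu_j(u^s)$. So the $j$-th piece is bounded by $3\nu_j(u^s)$.

\begin{lemma}\label{L:block}
Let $u$ solve the equation on the line from time $s$, with an $\cF_s$-measurable free wave $u^s$. Fix integers $j'$ and $1\le k\le m$. W.o.p.,
\[
\nu_{j'}(u^{s+k})\le\sum_{|j-j'|\le k+3}\nu_j(u^s)\exp\Big(\gamma k-\frac{\gamma(j-j')^2}{2k}+CLk^{2/3}\Big),
\]
and $|u|\le e^{CLk}\max_{|j-j'|\le k+3}\nu_j(u^s)$ on $[s,s+k]\times[j'-1,j'+1]$.
\end{lemma}

\begin{proof}
Condition on $\cF_s$. Each nonzero piece, divided by $\nu_j(u^s)$, generates a standard solution. Apply to it the second bound of Lemma~\ref{L:junction}(i), Proposition~\ref{P:gamma} and Corollary~\ref{C:basic}(ii). Then use $\sqrt{T^2-x^2}\le T-x^2/(2T)$ and add the pieces.
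\end{proof}

\subsection{Localization at one scale}

\begin{proposition}\label{P:step}
Let $u$ solve the equation on the line with a deterministic free wave satisfying $|u_0|\le1$ for $t\le2n$. Let $J$ be an interval of length at most $\exp(n^\kappa)$ containing a point $x_0$ at which $u_0$ is nondegenerate. There are $\cF_n$-measurable variables $\lambda\ge1$ and $x^*$ such that, with probability at least $1-Cn^{-0.01}$:
\begin{itemize}
\item[(i)] for all integers $j\in J$, we have $\nu_j(u^n)\le\lambda$, and $\nu_j(u^n)\le\lambda e^{-n^{0.01}}$ if $|j-x^*|\ge13\ell$;
\item[(ii)] $\int_n^{n+1}\int_{x^*-1}^{x^*+1}u^n(t,x)^2\,\ud x\,\ud t\ge n^{-9}\lambda^2$.
\end{itemize}
If $u_0\equiv1$, then outside a further event of probability $C\ell/|J|$, the point $x^*$ lies in $J$ at distance at least $20\ell$ from its endpoints.
\end{proposition}

\begin{proof}
\textbf{Step 1. The rings.} Consider the blocks $B_i=[i\ell,(i+1)\ell]$ that meet $J$. By the choice of $\kappa$, estimates that hold w.o.p.\ for each block hold w.o.p.\ for all of them at once.

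Let $\chi$ be a continuous cutoff with values in $[0,1]$, equal to one within $3\ell$ of $B_i$ and to zero beyond $4\ell$. With $f,g$ as in \eqref{E:free}, take on $[(i-5)\ell,(i+6)\ell)$ the data
\[
\chi f+1-\chi,\qquad\chi\,(g-g(i\ell)),
\]
together with the noise $W$. Extend the data and the noise periodically, and let $u_i$ be the resulting solution on the ring.

Since $|g-g(i\ell)|\le4$ on this interval, $u_i$ is standard. Its free term equals one near $(0,(i-5)\ell)$, so it is nondegenerate, and Sections~\ref{S:ring} and~\ref{S:amp} apply. Let $U_i$ be its envelope and
\[
Y_i=\max\{U_i(n,x):\mathrm{dist}(x,B_i)\le2\}.
\]
Variables $Y_i$ whose indices differ pairwise by at least $11$ are independent. Let $i^*$ be the first index that maximizes $Y_i$. Lemma~\ref{L:coarse}, applied to a block containing $x_0$, gives w.o.p.
\begin{equation}\label{E:Ylow}
Y_{i^*}\ge\exp(\gamma n-n^{3/4}).
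\end{equation}

\textbf{Step 2. Comparison with the line.} We claim that, w.o.p.,
\begin{equation}\label{E:compare}
\nu_j(u^n-u_i^n)\le\exp(\gamma n-n^{0.79})\quad\text{if }\mathrm{dist}(j,B_i)\le4.
\end{equation}
Divide $[0,n]$ into intervals with integer lengths between $m/2$ and $m$. Within $2\ell$ of $B_i$, the difference $u-u_i$ obeys the recursion of Lemma~\ref{L:block}, since over one interval it depends only on the common noise.

Iterate the recursion backward from time $n$. Stop each sequence of indices when it first leaves the $2\ell$-neighborhood of $B_i$. Sequences that never leave contribute nothing, since the initial data agree there. If a sequence leaves at time $s$, then \eqref{E:global} and Corollary~\ref{C:basic}(ii) bound $\nu_j(u^s-u_i^s)$ by $\exp(\gamma s+2n^{3/4})$. Such a sequence travels at least $\ell$. By the Cauchy--Schwarz inequality, its quadratic terms add up to at least $\gamma\ell^2/(2n)\ge\gamma n^{0.8}$. The error terms and the number of sequences contribute a factor $\exp(CLn^{0.7})$. This proves \eqref{E:compare}.

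\textbf{Step 3. Near-ties are rare.} Let $\mathcal S$ be a deterministic set of at least two indices, differing pairwise by at least $11$. Put $Z_i=\max_{i'\in\mathcal S\setminus\{i\}}Y_{i'}$. By independence and Proposition~\ref{P:amp},
\[
1\le\sum_{i\in\mathcal S}\bP(Y_i\ge Z_i)\le(1+n^{-0.01})\sum_{i\in\mathcal S}\bP\big(Y_i\ge e^{n^{0.01}}Z_i\big)+C|\mathcal S|e^{-n^c}.
\]
The events on the right are disjoint. So, with probability at least $1-Cn^{-0.01}$, the largest variable in $\mathcal S$ exceeds all the others by the factor $e^{n^{0.01}}$.

Now choose $\mathcal S$ at random, independently of $W$. Mark each index with probability $1/2$, and keep the marked indices that have no other mark within distance $10$. Two given indices at distance at least $11$ are both kept with probability at least $2^{-42}$. Hence, with probability at least $1-Cn^{-0.01}$,
\begin{equation}\label{E:gap}
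Y_i\le e^{-n^{0.01}}Y_{i^*}\quad\text{whenever }|i-i^*|\ge11.
\end{equation}

\textbf{Step 4. Conclusion.} Let $\lambda=n^4Y_{i^*}$, and let $x^*$ be the leftmost point attaining $Y_{i^*}$. For $j\in B_i$, Corollary~\ref{C:basic}(ii) gives $\nu_j(u_i^n)\le n^3Y_i$. Part (i) then follows from \eqref{E:Ylow}, \eqref{E:compare} and \eqref{E:gap}.

Apply Lemma~\ref{L:cells} to $u_{i^*}$ and the cell $Q$ containing $(n,x^*)$. With \eqref{E:Ylow} and \eqref{E:compare}, it gives $|u^n|\ge\eta Y_{i^*}/4$ on $E_Q$, which has area $\eta^4$. This proves (ii).

If $u_0\equiv1$, the $Y_i$ are i.i.d.\ within each residue class modulo $11$. On the event \eqref{E:gap}, $Y_{i^*}$ is the strict maximum of its class. A given index has this property with probability at most $C\ell/|J|$. Sum this over the boundedly many indices near the endpoints of $J$.
\end{proof}

\subsection{Iteration over scales}

\begin{proof}[Proof of Theorem~\ref{T:main}]
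We may assume that $K$ is large. We prove the following claim, with an absolute $c_1>0$ and with $t\le R\le\exp(t^{\kappa/2})$ in case (b).

\emph{With probability at least $1-CK^{-c_1}$, we have $\fm_t>0$, and $|u(t,\cdot)|\le\fm_t\exp(-K^{c_1})$ on $I$ outside some interval of length $K$.}

Define the remaining times $t_l$ and the step lengths $n_l$ by
\[
t_0=t,\qquad n_l=\lfloor t_l-t_l^{1/200}\rfloor,\qquad t_{l+1}=t_l-n_l.
\]
Let $l^*$ be the first index with $t_l\le K$. Then $n_{l^*}\ge K^{1/200}/2$, and $n_l^{0.005}\le t_{l+1}\le2n_l^{0.005}$ for $l\le l^*$.

For $l=0,\dots,l^*$, we apply Proposition~\ref{P:step} from time $t-t_l$, with $n=n_l$, conditionally on the past. At the first step, we divide $u_0$ by its supremum. It is then nondegenerate at some fixed point, for large $t$. In case (b), the first step uses $J=[-R-m,R+m]$. Pieces of $u^n$ with $j\notin J$ cannot influence $I$ at time $t$, and we discard them. In all other steps, we choose $J$ to contain $x_0$ and every $j$ with $\nu_j(u^n)\ne0$. Its length can be taken polynomial in $n$.

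After each step, split the free wave into two parts. The \emph{main part} consists of the pieces with $|j-x^*|<13\ell$, and the \emph{remainder} consists of the others. The main part is bounded by $n\lambda$ and agrees with $u^n$ near $(n,x^*)$. We divide it by $n\lambda$ and use it as the free term for the next step. By (ii), its nondegeneracy integral at $x^*$ is at least $n^{-11}$, which suffices both for $n_l$ and for $n_{l+1}$.

Let $\Lambda_l$ be the product of all normalizing factors up to and including step $l$. This sequence increases; put $\Lambda=\Lambda_{l^*}$. By linearity, $u(t,\cdot)$ on $I$ is the sum of the solutions generated by the last main part and by all the remainders. By (i) and Lemma~\ref{L:block}, the remainder of step $l$ contributes at most
\[
\Lambda_l\exp\big(-n_l^{0.01}+CLt_{l+1}\big)\le\Lambda\exp(-n_l^{0.009}),
\]
w.o.p.\ with respect to $n_l$.

Now let $n=n_{l^*}$ and $t'=t_{l^*+1}$. At time $t$, the solution generated by the last main part is supported in an interval of length $26\ell+2t'+2\le K$. Since $t'\ge L^4$, Lemma~\ref{L:start} shows that its absolute value is at least $2\Lambda$ for most $x$ with $|x-x^*|\le t'/2$. In case (b), these points belong to $I$. Indeed, with $\ell$ taken at the first step, all later main parts stay within $14\ell$ of the first $x^*$, which lies at least $19\ell$ inside $I$.

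It follows that $|u(t,\cdot)|\ge\Lambda$ on a subset of $I$ of measure at least $t'/2$. Hence $\fm_t\ge\Lambda$, and this remains true after undoing the dilation that set $\theta=4$. The total probability of failure is at most $C\sum_ln_l^{-0.01}\le Cn_{l^*}^{-0.01}$. This proves the claim.

The interval in the claim must contain $X_t$. Apply the claim with $K,2K,4K,\dots$, up to $t$, and sum the failure probabilities. This gives \eqref{E:main} with $c=(c_1\wedge\kappa)/8$. Finally, $\int_I|u(t,x)|^p\ud x\ge\fm_t^p$, and the support of $u(t,\cdot)$ in $I$ has length at most $C\exp(t^c)$. Integrating \eqref{E:main} gives \eqref{E:mass}.
\end{proof}

\appendix

\section{The small-ball inequality}\label{S:app}

We use Cartan's estimate \cite[Chapter I, Theorem 11]{Levin}. Let $F$ be analytic on $|z|\le2e\rho$, with $F(0)=1$ and $|F|\le M$, and let $0<\delta<1$. Then
\[
\log|F|\ge-\Big(2+\log\frac{3e}{2\delta}\Big)\log M
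\]
on $|z|\le\rho$, outside discs whose radii add up to at most $4\delta\rho$.

\begin{proof}[Proof of Lemma~\ref{L:small}]
Normalize $\|X\|_2=1$. The upper tail follows from Chebyshev's inequality. By hypercontractivity, $\|X\|_4\le\sum_k3^{k/2}\|X_k\|_2\le C$. The Paley--Zygmund inequality then shows that $\mathcal A=\{|X|\ge1/2\}$ has probability at least $c$. Let $\mathcal B=\{|X|\le e^{-s}\}$, with $s$ large.

Let $W'$ be an independent copy of the noise, and put $W_\varphi=W\cos\varphi+W'\sin\varphi$. Then $X_k(W_\varphi)$ is a trigonometric polynomial of degree at most $k$, with coefficients in the $k$-th chaos of $(W,W')$. By Parseval's identity and orthogonality,
\[
X(W_\varphi)=\sum_{j\in\bZ}\alpha_je^{ij\varphi},\qquad\sum_je^{40|j|}\bE|\alpha_j|^2\le A.
\]
The series is analytic on $|\mathrm{Im}\,\varphi|\le18$. There it is bounded by $M=\sum_j|\alpha_j|e^{18|j|}$, and $\bE M^2\le C$.

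On the event $\{W\in\mathcal A,\ M\le e^{\sqrt s}\}$, apply Cartan's estimate to $X(W_\varphi)/X(W)$ with $\rho=\pi$. It shows that $\{\varphi\in[0,\pi]:W_\varphi\in\mathcal B\}$ has measure at most $Ce^{-c\sqrt s}$. Therefore
\[
\int_0^\pi\bP(W\in\mathcal A,\ W_\varphi\in\mathcal B)\,\ud\varphi\le Ce^{-c\sqrt s}.
\]
Put $\sigma^2=\bP(\mathcal A)\bP(\mathcal B)$. Expanding the two indicators in Wiener chaos shows that the integrand is at least $\sigma^2-\sigma|\cos\varphi|$. Restricting the integral to $|\cos\varphi|\le\sigma/2$ gives $\sigma^3\le Ce^{-c\sqrt s}$, which is the required bound on $\bP(\mathcal B)$.
\end{proof}

\end{document}
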